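# Infinitely many solutions of the Brezis–Nirenberg problem on arbitrary domains in dimensions 3, 4 and 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimensions four and five the Brezis–Nirenberg problem has infinitely many sign-changing solutions on every smooth bounded domain, for every $\lambda>0$ that is not a Dirichlet eigenvalue. In dimension three the same holds on every smooth bounded domain throughout the Brezis–Nirenberg interval $(\lambda_*,\lambda_1)$. No symmetry, convexity, genericity or nondegeneracy is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a smooth bounded domain with Dirichlet eigenvalues $\lambda_1<\lambda_2\le\cdots$, and let $p=\frac{N+2}{N-2}$. The solutions of

$$-\Delta u=\lambda u+|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega \tag{1}$$

are the critical points in $H_0^1(\Omega)$ of

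$$J(u)=\frac12\int(|\nabla u|^2-\lambda u^2)-\frac1{p+1}\int|u|^{p+1}.$$

Let $S_\lambda=\inf\{\int(|\nabla u|^2-\lambda u^2):\|u\|_{p+1}=1\}$. Put $b=S_0^{N/2}/N$ and $\lambda_*=\inf\{\lambda:S_\lambda<S_0\}$. Brezis and Nirenberg [BN] found a positive solution for $\lambda_*<\lambda<\lambda_1$. Here $\lambda_*=0$ if $N\ge4$, and $0<\lambda_*<\lambda_1$ if $N=3$.

**Previous results.**

- For $N\ge7$, Devillanova and Solimini [DS1] obtained infinitely many solutions for every $\Omega$ and every $\lambda>0$. Schechter and Zou [SZ] obtained infinitely many sign-changing ones.
- For $N\le6$ and general $\Omega$, only finite lower bounds on the number of solutions were known [CFS, DS2, CW, CSZ]. For example, Clapp and Weth [CW] obtain about $(N+1)/2$ pairs when $N\ge4$. Existence of one nontrivial solution for all $\lambda>0$ and $N\ge4$ was completed in [HLWW].
- For $N\le6$, infinitely many solutions were known under symmetry assumptions [FJ, SWY]. In particular, Sun, Wei and Yang [SWY] treat the three-dimensional ball for every $\lambda>0$.

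Whether (1) has infinitely many sign-changing solutions on a general domain when $N\le6$ is Open Question 4 of Li, Vaira, Wei and Wu [LVWW]. Their Open Question 2 asks for unbounded energies. Infinite multiplicity on strictly star-shaped domains in $\mathbb R^3$ is the Generalized Brezis Open Problem of [SWY].

**New results.** In both theorems $\Omega$ is an arbitrary smooth bounded domain.

**Theorem A.** *Let $N\in\{3,4,5\}$ and $\lambda_*<\lambda<\lambda_1$. Then (1) has infinitely many sign-changing solutions with pairwise distinct energies.*

**Theorem B.** *Let $N\in\{4,5\}$, and suppose that $\lambda>\lambda_1$ is not an eigenvalue. For every sufficiently large integer $K$, (1) has a sign-changing solution $u_K$, and $J(u_K)-Kb\to0$.*

For $N=4,5$, these settle Open Question 4 for all $\lambda>0$ outside the spectrum. They do not cover the eigenvalues, dimension six, or $\lambda\notin(\lambda_*,\lambda_1)$ in dimension three.

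**Method.** As in [WY, SWY], the number $K$ of bubbles is the large parameter.

For Theorem A we subtract $K$ bubbles from a ground state, as in the crown solutions of [DMPP]. We sweep $\Omega$ by curves and place the bubbles on these curves. Their attraction, used as in Bahri–Coron [BC], makes the excess energy tend to zero. A parity argument on binary trees, borrowed from Gromov's waist theorem [Gr], keeps the min–max excess positive. This gives infinitely many critical values modulo $b$.

For Theorem B we maximize a Coulomb-type energy, in the spirit of the localized energy method [LNW].

## 2. Estimates uniform in the number of bubbles

From now on $N\in\{3,4,5\}$, so $p>2$. Write $f(s)=|s|^{p-1}s$, $\mathcal F(s)=|s|^{p+1}/(p+1)$ and $h=\operatorname{dist}(\cdot,\partial\Omega)$. The Dirichlet product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We identify $J'(u)$ with its gradient. Unmarked integrals are over $\Omega$.

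Let $\Gamma$ be the fundamental solution of $-\Delta$. Let $G=\Gamma-H$ denote both the Dirichlet Green function and the Green operator. We use the standard estimates

$$G(x,x')\asymp\frac{h(x)h(x')}{|x-x'|^{N-2}(|x-x'|+h(x))^2},\qquad |\nabla_xG|\le\frac{CG}{\min(h(x),|x-x'|)}. \tag{2}$$

By [GS], the kernel $G_2$ of $G^2$ satisfies $G_2\le C|x-x'|G$. Hence, for every $\theta>0$,

$$G_2(x,x')\le\theta G(x,x')+C_\theta h(x)h(x'). \tag{3}$$

A *configuration* is $z=(\varepsilon_i,x_i)_{i=1}^K\in((0,\infty)\times\Omega)^K$. Put $h_i=h(x_i)$ and

$$U_i=\Big(\frac{\sqrt{N(N-2)}\,\varepsilon_i}{\varepsilon_i^2+|x-x_i|^2}\Big)^{\frac{N-2}2},\qquad \rho_i=U_i^p,\qquad a_i=\int_{\mathbb R^N}\rho_i=c_N\varepsilon_i^{\frac{N-2}2},$$

$$V_i=G\rho_i,\qquad \psi_i=U_i-V_i,\qquad \beta_i=a_i^2H(x_i,x_i)\asymp(\varepsilon_i/h_i)^{N-2}.$$

We also put $\rho_0=1$ and $V_0=G1\asymp h$. Sums start at $i=1$ unless indicated. Define

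$$\Theta=\sum V_i,\quad \Theta_i=\Theta-V_i,\quad \Xi=V_0+\Theta,\quad \Xi_i=\Xi-V_i,\quad R=\min_{i\ge0}\Xi_i,$$

$$n_i=\beta_i+\langle V_i,\Xi_i\rangle,\qquad \mathcal N=\sum n_i.$$

We only consider configurations whose total interaction $\mathcal N$ is small. **All constants are independent of $K$. In Sections 2–5, $o(1)$ refers to $\mathcal N\to0$ and is uniform in $K$ and in the indices.**

The maximum principle gives $\psi_i=(1+o(1))a_iH(\cdot,x_i)\le Ca_ih_i^{2-N}$ in $\Omega$. The following one-bubble estimates are elementary:

$$\|\psi_i\|^2=\int_{\mathbb R^N}\rho_i\psi_i=(1+o(1))\beta_i,\qquad \langle V_i,V_0\rangle\asymp a_ih_i,\qquad \int V_i^2=o(n_i). \tag{4}$$

For the last one, note that $\beta_i+a_ih_i\ge ca_i^{N/(N-1)}$. Meanwhile $\int U_i^2$ is $O(a_i^2)$, $O(a_i^2|\log a_i|)$ and $O(a_i^{4/3})$ for $N=3,4,5$ respectively. Integrating (2) gives

$$|\nabla V_i|\le CV_i/\min(h,\varepsilon_i+|x-x_i|). \tag{5}$$

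We often use the inequality

$$s^{p-1}t^2\le\theta s^pt+C_\theta t^{p+1}\qquad(s,t\ge0). \tag{6}$$

We also use $\|\min(v_1,v_2)\|^2\le\langle v_1,v_2\rangle$ for nonnegative superharmonic $v_1,v_2\in H_0^1$. This holds because the minimum is superharmonic.

**Lemma 1.**

(a) *If $v\ge0$ is Lipschitz, superharmonic and zero on $\partial\Omega$, then $G(v^p)\le C\|v\|^{p-1}v$.*

(b) *If $0\le g\le1$, then $G(g\rho_i)\le C\big(a_i^{-1}\int g\rho_i\big)^{1/6}V_i$.*

*Proof.* (a) Fix $x$, and let $G_x=G(x,\cdot)$ and $v_s=\min(v,sG_x)$. Then $\|v_s\|\le\|v\|$ and $\|v_s\|^2\le s\int G_x(-\Delta v_s)\le sv(x)$. By Sobolev's inequality,

$$\int_{\{sG_x/2<v\le sG_x\}}G_xv^p\le\frac Cs\min\big(sv(x),\|v\|^2\big)^{\frac{p+1}2}.$$

Sum over $s\in2^{\mathbb Z}$.

(b) Let $r=2^k\varepsilon_i$ and $B_k=B(x_i,r)$. For $x'\in B_0$ and $x''\in B_k\cap\Omega$, (2) gives

$$G(x,x'')\le C2^k\big(1+r/|x-x''|\big)^{N-1}G(x,x').$$

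When $|x-x_i|\ge2r$, this follows from $h(x'')\le C2^kh(x')$. Otherwise use $h(x'')\le|x-x''|+h(x)$ and $r+h(x)\le C2^kh(x')$.

Now $\rho_i\le Ca_i\sum_{k\ge0}4^{-k}|B_k|^{-1}1_{B_k}$ and $\frac65(N-1)<N$. Therefore

$$\Big(a_i^{-1}\int G_x^{6/5}\rho_i\Big)^{5/6}\le C\inf_{B_0}G_x\le Ca_i^{-1}V_i(x).$$

Hölder's inequality concludes the proof. ∎

Part (b) has two consequences. First,

$$G\big(U_i^{p-1}\min(U_i,v)\big)=o(V_i)\quad\text{if }v\ge0,\ \|v\|_{p+1}=o(1). \tag{7}$$

Second, let $v$ be a positive Green potential such that $v/v(x_i)\to1$ uniformly on $B(x_i,T\varepsilon_i)$ for each fixed $T$. Part (b) controls the tails, so

$$\int gv=v(x_i)\Big(\int_{\mathbb R^N}g+o(a_i)\Big)\quad\text{whenever }|g|\le C\rho_i. \tag{8}$$

**Lemma 2.**

(a) *For $\phi\in H_0^1$,*

$$\sum_{i\ge0}\Big\|\frac{V_i\phi}\Xi\Big\|^2\le\|\phi\|^2,\qquad \sum_{i\ge0}\int\frac{\rho_i\phi^2}\Xi\le\|\phi\|^2,\qquad \int\Xi^{p-1}\phi^2\le C\|\phi\|^2.$$

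(b) *We have $\|R\|^2+\int\Xi^pR\le C\mathcal N$ and $\int\Xi^{p-1}R^2=o(\mathcal N)$.*

(c) *We have $G(\Xi^p)+G\Xi\le C\Xi$, $G\Theta=o(\Xi)$ and $\int\Theta^2=o(\mathcal N)$. If $0\le v\le\Xi$ and $\|v\|_{p+1}=o(1)$, then $G(\Xi^{p-1}v)=o(\Xi)$.*

*Proof.* The function $R$ is superharmonic, so

$$\|R\|^2\le\langle R,\Xi\rangle\le\sum_{i\ge0}\langle\Xi_i,V_i\rangle\le2\mathcal N.$$

Since $\Xi=R+\max_{i\ge0}V_i$, we also have

$$\Xi^{p-1}\le C\,\Xi^{-1}\sum_{i\ge0}\rho_i+CR^{p-1},\qquad \Xi^p\le C\sum_{i\ge0}\rho_i+CR^p. \tag{9}$$

Together with (6), this proves (b).

For (a), apply the identity $\|V\chi\|^2=\int V^2|\nabla\chi|^2+\int V(-\Delta V)\chi^2$ with $\chi=\phi/\Xi$. Comparing $V=\Xi$ with the $V_i$ gives the first two bounds. The third follows from (9) and Sobolev's inequality.

The first two bounds in (c) follow from (9), Lemma 1(a) and (3). Applied without bubble $i$, they give $G\Theta_i=o(\Xi_i)$. Hence $\int\Theta^2=\sum(\int V_i^2+\int\rho_iG\Theta_i)=o(\mathcal N)$. Finally,

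$$\Xi^{p-1}v\le C\sum U_i^{p-1}\min(U_i,v)+C\min(1,v)+CR^p.$$

Apply (7), elliptic $C^1$ estimates and Lemma 1(a) to the three terms. ∎

## 3. Finite-dimensional reduction

### The background

In the setting of Theorem A, let $\mathcal C$ be the set of positive least-energy solutions, and let $c_0<b$ be their energy. By [BN] and elliptic regularity, $\mathcal C$ is nonempty and compact in $C^2(\overline\Omega)$. Its elements are comparable to $h$.

Let $\Pi$ project onto the span $E$ of the first $m$ eigenfunctions. Choose $m$ so large that

$$\lambda_{m+1}>2\|\lambda+f'(u)\|_\infty,\qquad J''(u)[\Pi u,\Pi u]<0\qquad(u\in\mathcal C).$$

Then $\Pi$ is injective on $\mathcal C$. For $y\in E$ near $\Pi\mathcal C$, the implicit function theorem gives a unique $w_y$ near $\mathcal C$ with $\Pi w_y=y$ and $\zeta_y:=J'(w_y)\in E$.

The function $J_0(y)=J(w_y)-c_0$ has gradient $\zeta_y$ and is real analytic. Indeed, $w\mapsto h^p(w/h)^p$ is analytic from $\{w\in C^1(\overline\Omega):w|_{\partial\Omega}=0,\ \inf w/h>0\}$ to $L^\infty$.

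On $\Pi\mathcal C$ we have $J_0''(y)[y,y]\le J''(w_y)[y,y]<0$. Thus

$$\mathcal M=\{y:\langle\zeta_y,y\rangle=0\}$$

is, near $\Pi\mathcal C$, a hypersurface transverse to the radial direction. For $y\in\mathcal M$, the function $w_y$ lies on the Nehari manifold. Hence $J_0\ge0$ on $\mathcal M$, with equality exactly on $\Pi\mathcal C$.

We shrink $\mathcal M$ to a small neighborhood of $\Pi\mathcal C$ on which $w_y\asymp w_y-\zeta_y\asymp h$. On the boundary of this neighborhood, $J_0$ has a positive lower bound. Put $w=w_y$ and $Y=E\cap y^\perp$, so that $\zeta_y\in Y$.

In the setting of Theorem B there is no variable $y$. We put $w=\zeta_y=0$ and $Y=\{0\}$, and let $E$ be spanned by the eigenfunctions with eigenvalue below $\lambda$.

In both settings, $J''(w)$ is uniformly positive definite on $E^\perp$ and uniformly negative definite on $E_-=E\cap Y^\perp$.

### The linear theory

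Put $W=w-\Theta$. Then $J'(W)=\zeta_y-G\mathcal E$, where

$$\mathcal E=f(W)-f(w)+\sum\rho_i-\lambda\Theta.$$

Expanding about the largest of $V_0,\dots,V_K$ gives $|\mathcal E|\le C(\Xi^{p-1}R+\sum U_i^{p-1}\psi_i+\Theta)$. By (4), (7) and Lemma 2,

$$G|\mathcal E|=o(\Xi),\qquad \int|\mathcal E|\Xi\le C\mathcal N,\qquad\text{and so}\qquad \big\|G|\mathcal E|\big\|^2=o(\mathcal N). \tag{10}$$

Let $D_i=a_i\partial_{a_i}$, and define

$$Z_{i0}=D_iU_i,\qquad Z_{il}=\varepsilon_i\partial_{x_i^l}U_i\ \ (1\le l\le N),\qquad g_{il}=-\Delta Z_{il}.$$

Then $|g_{il}|\le C\rho_i$ and $\int_{\mathbb R^N}g_{i0}=a_i$. Let $\mathcal L_i$ be the bilinear form of $-\Delta-pU_i^{p-1}$ on $\dot H^1(\mathbb R^N)$. Its kernel is spanned by the $Z_{il}$. It is negative on $U_i$ and coercive on the orthogonal complement of all these functions [BE].

Let $P\chi=G(-\Delta\chi)$ be the projection onto $H_0^1$, and put $\mathcal T=Y+\operatorname{span}\{PZ_{il}\}$.

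**Lemma 3.** *For small $\mathcal N$, the restriction of the form $J''(W)$ to $\mathcal T^\perp$ is uniformly invertible.*

*Proof.* Let $\mathcal H=H_0^1\oplus(\dot H^1)^K$ and $\mathcal L=J''(w)\oplus\bigoplus\mathcal L_i$. By Lemma 2(a), $T\phi=(V_i\phi/\Xi)_{i\ge0}$ defines a map into $\mathcal H$ of norm at most one. Pointwise,

$$\Big|\lambda+f'(W)-(\lambda+f'(w))\frac{V_0^2}{\Xi^2}-\sum f'(V_i)\frac{V_i^2}{\Xi^2}\Big|\le C\Xi^{p-2}R+C\frac\Theta\Xi.$$

Here $\Xi^{p-2}R\le\theta\Xi^{p-1}+C_\theta R^{p-1}$. The functions $R^{p-1}$, $\Theta/\Xi$ and $f'(U_i)-f'(V_i)$ are $o(1)$ in $L^{N/2}$. Thus

$$J''(W)[\phi,\chi]=\langle\phi,\chi\rangle-\langle T\phi,T\chi\rangle+\mathcal L[T\phi,T\chi]+o(1)\|\phi\|\|\chi\|. \tag{11}$$

For $v=(v_i)\in E\oplus\bigoplus\operatorname{span}\{U_i,Z_{il}\}$, put $\bar v=\sum_{i\ge0}Pv_i$. The off-diagonal Gram entries are $O(\langle V_i,V_j\rangle)$, with row sums $O(\mathcal N)$. Hence $\|\bar v\|=(1+o(1))\|v\|$. Also,

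$$|\langle\phi-V_i\phi/\Xi,v_i\rangle|^2\le C\|v_i\|^2\int\rho_i\Xi_i\int\frac{\rho_i\phi^2}\Xi.$$

Therefore $T^*v=\bar v+o(\|v\|)$. Since $\|T\|\le1$, it follows that $T\bar v=v+o(\|v\|)$.

Let $\phi\in\mathcal T^\perp$ have norm one. The component of $T\phi$ in $Y\oplus\bigoplus\operatorname{span}\{Z_{il}\}$ is $o(1)$. Let $v$ be its component in $E_-\oplus\bigoplus\mathbb RU_i$. Then $\chi=\phi-2\bar v$ is bounded and lies within $o(1)$ of $\mathcal T^\perp$. By (11),

$$J''(W)[\phi,\chi]\ge1-\|T\phi\|^2+c\|T\phi\|^2-o(1)\ge c/2.\qquad∎$$

For Theorem A put $\widetilde W=W$. For Theorem B put $\mathsf G=(-\Delta-\lambda)^{-1}$ and

$$\widetilde W=-\mathsf G\sum\rho_i=W-\lambda\mathsf G\Theta.$$

Give the parameters the metric $|dy|^2+\sum\varepsilon_i^{-2}(d\varepsilon_i^2+|dx_i|^2)$. Since $\|\Theta\|_2=o(1)$, both $\widetilde W-W$ and its derivatives along unit vectors are $o(1)$ in $H_0^1$.

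**Lemma 4.** *For small $\mathcal N$ there is a unique small $\phi\in\mathcal T^\perp$ such that $u=\widetilde W+\phi$ satisfies*

$$J'(u)=\zeta+\sum_{i,l}c_{il}PZ_{il},\qquad\zeta\in Y. \tag{12}$$

*It is $C^1$ in the parameters. With $\mathsf e=\|J'(\widetilde W)-\zeta_y\|$,*

$$\|\phi\|+\|\zeta-\zeta_y\|+|c|_{\ell^2}\le C\mathsf e,\qquad J(u)=J(\widetilde W)+O(\mathsf e^2).$$

*Moreover, $\|J'(u)\|\le C|\nabla_{y,z}J(u)|$.*

*Proof.* Lemma 2(a) and Young's inequality give $\|J''(W+\phi)-J''(W)\|\le C\|\phi\|$ for $\|\phi\|\le1$. All but the last assertion now follow from (10), Lemma 3 and the contraction principle.

By the Gram estimate and the transversality of $\mathcal M$, there is a unit parameter vector $X$ with $J'(u)X\widetilde W\ge c\|J'(u)\|$. Differentiating the constraint $\phi\perp\mathcal T$ gives $|J'(u)X\phi|\le C\|J'(u)\|\|\phi\|$. This proves the last assertion. ∎

By elliptic regularity, $u\in C^2(\overline\Omega)$.

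## 4. The reduced energy on a ground state

Sections 4–6 concern Theorem A. Put $F=J(u)-c_0-Kb$ and

$$L_i=\langle V_i,w-\zeta_y\rangle\asymp a_ih_i,\qquad I_i=\langle V_i,\Theta_i\rangle.$$

Thus $n_i\asymp L_i+\beta_i+I_i$. Let $L$, $B$, $I$ be the sums of the $L_i$, $\beta_i$, $I_i$.

**Lemma 5.** $F=J_0(y)+L+\frac12B-\frac12I+o(\mathcal N)$.

*Proof.* Expanding about the largest of $V_0,\dots,V_K$ gives

$$\mathcal F(W)=\mathcal F(w)-f(w)\Theta+\sum\big[\mathcal F(V_i)+V_i^p(\Theta_i-w)\big]+O(\Xi^{p-1}R^2).$$

By (7), replacing $V_i^p$ by $\rho_i$ changes the integral by $o(n_i)$. Expanding about $U_i$ and using (4) and (6) gives

$$\tfrac12\|V_i\|^2-\int\mathcal F(V_i)=b+\tfrac12\beta_i+o(\beta_i).$$

Insert these in $J(W)$ and use Lemma 2. Finally, $J(u)-J(W)=o(\mathcal N)$ by (10). ∎

**Lemma 6.** *Pointwise, $|\phi|=o(\Xi)$.*

*Proof.* Let $\Phi=G|\Delta\phi|\ge|\phi|$. By (12),

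$$|\Delta\phi|\le C\Big(|\phi|+\Xi^{p-1}|\phi|+|\phi|^p+|\mathcal E|+\|\zeta-\zeta_y\|+\sum|c_{il}|\rho_i\Big).$$

The right side is $o(1)$ in $H^{-1}$, so $\|\Phi\|=o(1)$. Since $\Xi^{p-1}\Phi\le\Xi^{p-1}\min(\Xi,\Phi)+\Phi^p$, Lemma 2(c) and (10) give

$$\Phi\le CG\Phi+CG(\Phi^p)+o(\Xi).$$

Lemma 1(a) gives $G(\Phi^p)=o(\Phi)$, and (3) gives $G\Phi\le\theta\Phi+C_\theta\|\Phi\|h$. Choose $\theta$ small and absorb. ∎

The next lemma has an error that is small relative to the interaction of a single bubble, however small that bubble is.

**Lemma 7.** $D_iF=L_i+\beta_i-\int g_{i0}\Theta_i+o(n_i)$.

*Proof.* Put $\tau=\int\rho_i|\phi|$ and $W_i=w-\Theta_i$. By (4), (6), (7), and Lemma 2 applied without bubble $i$,

$$\int\big(\rho_i(\Xi_i+\psi_i)+\Xi_i^pV_i+\Xi V_i\big)\le Cn_i,\qquad \int U_i^{p-1}\psi_i(\Xi_i+\psi_i)=o(n_i). \tag{13}$$

Let $\chi\in\dot H^1$ satisfy $|\Delta\chi|\le C\rho_i$. The maximum principle gives $|\chi|\le CU_i$, $|P\chi|\le CV_i$ and $|\chi-P\chi|\le C\psi_i$. We claim that

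$$J'(u)P\chi=\langle\zeta_y,P\chi\rangle+\mathcal L_i[\phi,\chi]-p\int U_i^{p-1}\chi\,(W_i+\psi_i)+o(n_i+\tau). \tag{14}$$

Considering separately $\Xi_i\le U_i$ and $\Xi_i>U_i$, Lemma 6 gives

$$|f(u)-f(W)-pU_i^{p-1}\phi|\,V_i\le o(1)\big[\rho_i(\psi_i+\Xi_i+|\phi|)+\Xi_i^pV_i\big].$$

With (13), this yields $J'(u)P\chi=J'(W)P\chi+\mathcal L_i[\phi,\chi]+o(n_i+\tau)$.

To compute $J'(W)P\chi$, let $\mathcal E_i$ be the error of the configuration without bubble $i$. By (10), $\int|\mathcal E_i|V_i=o(n_i)$. Moreover,

$$\mathcal E-\mathcal E_i=f(W_i-V_i)-f(W_i)+\rho_i-\lambda V_i.$$

With $v=\min(V_i,\Xi_i)$, we have

$$|f(W_i-V_i)-f(W_i)+V_i^p-pV_i^{p-1}W_i|\,V_i\le C\Xi^{p-1}v^2.$$

The right side has integral $o(n_i)$ by (6), since $\|v\|^2+\int\Xi^pv\le Cn_i$. By (13), we may now linearize $\rho_i-V_i^p$ and replace $V_i,P\chi$ by $U_i,\chi$. This proves (14).

Choose $\chi$ orthogonal to the $Z_{il}$ and solving

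$$-\Delta\chi-pU_i^{p-1}\chi=\rho_i\operatorname{sgn}\phi-\sum_ld_lg_{il}$$

for suitable constants $d_l$. Under stereographic projection, $\chi/U_i$ solves an equation for $-\Delta_{S^N}-N$ with bounded right side. Hence $|\Delta\chi|\le C\rho_i$.

For this $\chi$ we have $\mathcal L_i[\phi,\chi]=\tau$, while (12) gives $J'(u)P\chi=O(n_i)$. So (14) implies $\tau\le Cn_i$.

Finally,

$$D_iF=-J'(u)PZ_{i0}-\sum_lc_{il}\int(D_ig_{il})\phi,$$

and the last term is $o(\tau)$. Taking $\chi=Z_{i0}$ in (14) gives

$$D_iF=\int g_{i0}(w-\zeta_y+\psi_i-\Theta_i)+o(n_i).$$

Here $\int g_{i0}(w-\zeta_y)=L_i+O(a_i\varepsilon_i)$ and $\int g_{i0}\psi_i=(1+o(1))\beta_i$. ∎

## 5. A descent direction

The following proposition will keep the min–max deformation in the region where $\mathcal N$ is small.

**Proposition 8.** *There is $\delta>0$, independent of $K$, with the following property. Whenever $\mathcal N\le\delta$ and $F\le\delta\mathcal N$, there is a parameter vector $X$ such that*

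$$X\varepsilon_i\ge0\ \text{ for all }i,\qquad XF<-\delta|X\mathcal N|.$$

*Proof.* Otherwise there is a sequence of parameter points, with varying $K$, along which $\mathcal N\to0$, $F\le o(\mathcal N)$, and

$$XF\ge-o(1)|X\mathcal N|\quad\text{whenever all }X\varepsilon_i\ge0. \tag{15}$$

We pass to subsequences freely. Note that $|D_i\mathcal N|\le Cn_i$.

Call $i$ *clear* if $\min_{j\ne i}(\varepsilon_j+|x_i-x_j|)/\varepsilon_i\to\infty$. For clear $i$, (5), (8) and Lemma 7 give

$$I_i=(1+o(1))a_i\Theta_i(x_i),\qquad D_iF=L_i+\beta_i-I_i+o(n_i). \tag{16}$$

*Step 1: all bubbles are clear, uniformly.* Choose $M\to\infty$ with $M^{2N}\mathcal N\to0$. Say that $j\ne i$ is *inside* $i$ if $\varepsilon_j+|x_i-x_j|\le M\varepsilon_i$. In that case $h_j\asymp h_i$ and

$$\mathcal N\ge I_j\ge cM^{2-N}a_j/a_i.$$

It follows that $\varepsilon_j=o(\varepsilon_i)$ and $L_j+\beta_j=o(I_j)$.

If such $j$ exist, take one with smallest $\varepsilon_j$. Nothing is inside it, so it is clear. Then $D_jF\le-cn_j$, contradicting (15).

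Thus (16) holds for every $i$, and $|x_i-x_j|/\max(\varepsilon_i,\varepsilon_j)\to\infty$ uniformly. By (15), $I_i\le2(L_i+\beta_i)$. With $\Lambda_i=a_i/h_i^{N-1}$, this gives

$$\sum_{j\ne i}a_jG(x_i,x_j)\le Ch_i(1+\Lambda_i). \tag{17}$$

In Steps 2 and 3 we show that the $\Lambda_i$ are uniformly bounded.

*Step 2: selecting a bubble near the boundary.* Suppose $\Lambda_{i_0}\to\infty$. Then $h_{i_0}\to0$. Choose a new $M\to\infty$ with $M^{2N}=o(\Lambda_{i_0})$. Starting at $i_0$, pass from $i$ to $j$ as long as there is a $j$ with

$$|x_j-x_i|\le Mh_i,\qquad h_j\le(1-1/M)h_i.$$

The process ends at some $k$ with $|x_k-x_{i_0}|\le M^2h_{i_0}$. By (2) and (17), $1+\Lambda_k\ge cM^{-2N}\Lambda_{i_0}\to\infty$. Hence $n_k\asymp\beta_k$ and $a_kh_k=o(\beta_k)$.

Suppose $|x_j-x_k|=sh_k$ with $j\ne k$ and $s\le1/4$. Then (17) at $k$ gives $a_j\le Ca_k$, and (17) at $j$ gives $a_ks^{2-N}\le Ca_k$. So $s\ge c$.

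Fix a ball $\mathcal B=B(x_k,c'h_k)$ whose double lies in $B(x_k,h_k/2)$ and contains no other center. On $\mathcal B$, for $j\ne k$, (8) and Lemma 1(b) give

$$V_j=(1+o(1))a_jG(\cdot,x_j),\qquad h_k^2\rho_j=o(V_j).$$

By (17), $\Xi_k\le Ca_kh_k^{2-N}$ on $\mathcal B$.

Let $\nu=\nabla h(x_k)$, and consider

$$\tilde u(x)=-a_k^{-1}h_k^{N-2}u(x_k+h_kx).$$

The rescaled domains converge to $\{x\cdot\nu>-1\}$. By Lemma 6, (12) and elliptic estimates, $\tilde u\to\Gamma+q$ in $C^1_{\rm loc}(B(0,c')\setminus\{0\})$. Here

$$q=q_1-\Gamma(\cdot+2\nu)$$

is harmonic, and $q_1$ is the limit of the rescaled sum $\sum_{j\ne k}a_jG(\cdot,x_j)$.

For any sequence of indices $j\ne k$, the rescaled functions $G(\cdot,x_j)/G(x_k,x_j)$ subconverge to one of two limits.

- If the pole escapes to infinity, the limit is $1+x\cdot\nu$.
- Otherwise the limit is a multiple of the half-space Green function. By the choice of $k$, its pole $x'\ne0$ satisfies $x'\cdot\nu\ge0$.

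Both limits have nonnegative $\nu$-derivative at $0$. Since the sequence of indices was arbitrary, $\partial_\nu q_1(0)\ge0$. Therefore $\partial_\nu q(0)>0$.

*Step 3: moving this bubble inward.* Let $X=h_k\nu\cdot\partial_{x_k}$ and $\xi=h_k\eta\nu$. Here $\eta$ is a standard cutoff supported in $\mathcal B$ and equal to one on $\frac12\mathcal B$. Write

$$XF=J'(u)[Xu+\xi\cdot\nabla u]-J'(u)[\xi\cdot\nabla u].$$

Let $g=-\Delta\zeta+\sum c_{jl}g_{jl}$, so $|g|\le C+o(1)\sum\rho_j$. After differentiating the constraints, the first term becomes

$$\int g\,(X+\xi\cdot\nabla)W-\int\Big(\sum_lc_{kl}Xg_{kl}+\operatorname{div}(g\xi)\Big)\phi. \tag{18}$$

On $\frac12\mathcal B$, the operator $X+\xi\cdot\nabla$ annihilates $U_k$ and the $g_{kl}$. The maximum principle gives $|X\psi_k|\le C\psi_k$ in $\Omega$ and $|XV_k|\le CV_k$ outside $\frac12\mathcal B$. Thus

$$|(X+\xi\cdot\nabla)W|\le C\min(V_k,a_kh_k^{2-N}),$$

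and the first integral in (18) is $O(a_kh_k)+o(n_k)$.

The bracket in the second integral is bounded by

$$C\rho_k1_{\Omega\setminus\frac12\mathcal B}+C\Big(1+\sum_{j\ne k}\rho_j\Big)1_{\mathcal B}.$$

Its integral against $\Xi$ is $O(n_k)$, because $\Xi\le CV_k$ on $\mathcal B$. By Lemma 6, the whole of (18) is $o(\beta_k)$.

Next, integration by parts gives

$$J'(u)[\xi\cdot\nabla u]=\int D\xi[\nabla u,\nabla u]-\int\operatorname{div}\xi\,\Big(\tfrac12|\nabla u|^2-\tfrac\lambda2u^2-\mathcal F(u)\Big).$$

The integrands are supported in $\mathcal B\setminus\frac12\mathcal B$. After division by $a_k^2h_k^{2-N}$, the terms without gradients vanish in the limit.

To evaluate the remaining limit, replace $\Gamma$ near $0$ by a smooth radial function $\tilde\Gamma$ and integrate back by parts. The result is

$$\int(-\Delta\tilde\Gamma)\,\partial_\nu(\tilde\Gamma+q)=\partial_\nu q(0)>0.$$

Hence $XF\le-c\beta_k$.

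On the other hand, $\int_{\mathcal B}|XV_k|\le C\int_{\mathcal B}V_k$, and each $\rho_j$ with $j\ne k$ is comparable to a constant on $\mathcal B$. Together with $|X\beta_k|\le C\beta_k$ and the bound on $XV_k$ outside $\mathcal B$, this gives $|X\mathcal N|\le C\beta_k$. We have contradicted (15).

*Step 4: conclusion.* Now $\Lambda_i\le C$, so $\beta_i\le CL_i$ and $\mathcal N\le CL$. Take $X=\sum D_i$. By (16) and Lemma 5,

$$XF=2F-2J_0-L+o(\mathcal N)\le-c\mathcal N.$$

Since $|X\mathcal N|\le C\mathcal N$, this contradicts (15). ∎

## 6. Proof of Theorem A

Let $K=2^n$ be large. From now on $o(1)$ refers to $K\to\infty$. Put

$$\gamma=\begin{cases}1/\log K,&N=3,\\ K^{3-N},&N=4,5,\end{cases}\qquad \kappa=\sqrt\gamma,\qquad \alpha=K^{3/2-N}.$$

We work on the parameter manifold $\{y\in\mathcal M,\ \mathcal N<2\kappa\}$.

### A sweepout by curves

Take a smooth triangulation of $\overline\Omega$ and subdivide it barycentrically. Define a map $\pi=(\pi_1,\dots,\pi_{N-1})$, affine on each simplex in its simplicial coordinates. Give $\pi_1$ the value zero at boundary vertices and values in $(0,1)$ at interior vertices. Choose all free vertex values generically.

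Then $\pi_1\asymp h$, and $\pi$ has rank $N-1$ on each $N$-simplex. Each fiber of $\pi$ is therefore a union of boundedly many arcs of bounded length.

Fix $x_0$ in the interior of an $N$-simplex. Choose a diffeomorphism $\iota$ of $\mathbb R^N$ such that $\iota(x_0)=0$ and $\pi-\pi(x_0)=(\iota_2,\dots,\iota_N)$ near $x_0$.

### The test family

Fix $y_0\in\Pi\mathcal C$. Identify $(x_1,\dots,x_K,a)$ with the parameter point having $y=y_0$ and all $a_i=a$. Define

$$\mathcal O=\{a>K^{-10},\ \ \pi_1(x_i)>K^{-7/8}\text{ for all }i,\ \ \mathcal N<\kappa\}\subset\mathbb R^{NK+1},$$

$$\mathcal D=\{(x,a)\in\overline{\mathcal O}:\pi(x_1)=\dots=\pi(x_K)\}.$$

Consider a point of $\mathcal D$, and put $t=\pi_1(x_i)$. Let $C/K\le r\le ct$. The fiber is covered by $O(1/r)$ sets of diameter $r$. By Cauchy–Schwarz, at least $cK^2r$ pairs $i\ne j$ satisfy $|x_i-x_j|\le r$.

Each such pair has $\langle V_i,V_j\rangle\ge ca^2(\varepsilon_i+r)^{2-N}$. Since $\mathcal N=o(1)$, this first gives $\varepsilon_i=o(1/K)$. Summing over dyadic $r$ then gives $I\ge cK^2a^2/\gamma$. Consequently,

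$$B\le CKa^2t^{2-N}=o(I),\qquad L\le CKat\le Ct\sqrt{\gamma I}.$$

By Lemma 5,

$$F+c\mathcal N\le2L-\tfrac14I\le\min(CKa,\ C_1t^2\gamma).$$

Checking the three kinds of boundary point, we obtain

$$F\le C_1\gamma\ \text{ on }\mathcal D,\qquad F\le o(\alpha)\ \text{ on }\mathcal D\cap\partial\mathcal O. \tag{19}$$

### The dual set

Label the bubbles by the leaves of the binary tree of depth $n$. For a node $\omega$ of depth $|\omega|$, let $m_\omega$ be the average of $\iota(x_i)$ over the leaves below $\omega$. Denote its children by $\omega0$ and $\omega1$. For a small fixed $\ell>0$, define

$$\Psi(z)=\Big(\big(|m_{\omega0}-m_{\omega1}|-\ell\,2^{-9|\omega|/8}\big)_{|\omega|<n},\ \ m_{\rm root},\ \ \sum a_i-\alpha\Big)\in\mathbb R^{K+N}.$$

Suppose $\Psi=0$. Then all $x_i$ are close to $x_0$. Because $2^{-9/8}<1/2$, their mutual distances are at least $cK^{-9/8}$. Hence $L\asymp\alpha$ and

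$$B+I\le C\alpha^2K^{9(N-2)/8}=o(\alpha).$$

Since $J_0\ge0$, Lemma 5 gives

$$F\ge c_1\alpha\quad\text{on }\{\Psi=0\}. \tag{20}$$

### A Palais–Smale sequence

We claim that, for each large $K$, the infimum of $\|J'(u)\|$ on

$$\mathcal W=\{c_1\alpha/4\le F\le2C_1\gamma\}$$

is zero.

Suppose not. Use Lemma 4 where $\mathcal N<\kappa$, and Proposition 8 where $\mathcal N\ge\kappa$. For some finite $M$, depending on $K$, each point of $\mathcal W$ then has a vector $X$ with

$$XF<-1,\qquad X\log\varepsilon_i>-M,\qquad\text{and}\qquad \delta\,X\mathcal N<-XF\ \text{ if }\mathcal N\ge\kappa.$$

These conditions are convex, stable under small changes of the point, and invariant under permutations. A partition of unity and averaging give a smooth permutation-equivariant field satisfying them. Cut it off so that it vanishes outside $\mathcal W$ and is unchanged on $\{c_1\alpha/2\le F\le C_1\gamma\}$.

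Its flow $\eta_s$ exists on $\overline{\mathcal O}$ for all $s\ge0$. Indeed, along an orbit $\mathcal N\le\kappa+2C_1\gamma/\delta<2\kappa$. The scales stay bounded below, and so the centers stay away from $\partial\Omega$. Finally, $J_0\le F+C\mathcal N=o(1)$ keeps $y$ in a compact subset of $\mathcal M$.

Consider the homotopy

$$\mathcal A_s(x,a)=\Big(\big(\pi(x_i)-\tfrac1K\textstyle\sum_j\pi(x_j)\big)_i,\ \ \Psi(\eta_s(x,a))\Big).$$

Its target has dimension $(N-1)(K-1)+K+N=NK+1$.

The automorphism group $\Sigma$ of the tree has order $2^{K-1}$. It acts freely on $\overline{\mathcal O}$, because the centers are distinct, and $\mathcal A_s$ is equivariant. Thus $\mathcal A_s$ is a section of a vector bundle of rank $NK+1$ over $\overline{\mathcal O}/\Sigma$.

By (19) and (20), this section never vanishes on the boundary. Its mod 2 zero count is therefore independent of $s$. For large $s$ it has no zeros, since $F\le c_1\alpha/2$ on $\eta_s(\mathcal D)$.

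At $s=0$, the zeros are exactly the configurations with

$$a=\alpha/K,\qquad m_{\rm root}=0,\qquad m_{\omega0}-m_{\omega1}=\pm\ell\,2^{-9|\omega|/8}(1,0,\dots,0).$$

They lie in $\mathcal O$, since $\mathcal N\asymp\alpha$ there, and they form a single $\Sigma$-orbit.

These zeros are nondegenerate. In the coordinates $\iota$, the linearized $\pi$-equations and $m_{\rm root}$ determine the last $N-1$ coordinates of every center. The remaining equations determine the first coordinates and $a$.

The mod 2 count at $s=0$ is therefore one. This contradiction proves the claim.

### Passing to the limit

Fix a large $K$. We have a bounded Palais–Smale sequence $u^k=w^k-\Theta^k+\phi^k$ with

$$J(u^k)\to c_0+Kb+d_K,\qquad 0<d_K\le2C_1\gamma.$$

By Struwe's global compactness theorem [St], a subsequence converges weakly to a solution $u_K$ of (1). The limiting energy is $J(u_K)$ plus the energies of finitely many nonzero blow-up limits $v$. Each $v$ is a finite-energy solution of $-\Delta v=f(v)$, either in $\mathbb R^N$ or in a half-space with zero boundary values.

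Since $(u^k)_+\le w^k+|\phi^k|$, every blow-up limit has $\|v_+\|_{p+1}=o(1)$. Testing its equation with $v_+$ forces $v_+=0$. There is no such nonzero solution in a half-space [EL]. In $\mathbb R^N$, $-v$ is a standard bubble [CGS], of energy $b$. Hence

$$J(u_K)\equiv c_0+d_K\pmod b. \tag{21}$$

As $d_K>0$ and $d_K\to0$, the energies $J(u_K)$ take infinitely many values.

It remains to show that $u_K$ changes sign for large $K$. It is $L^2$-close to $\mathcal C$, so its positive part is nonzero. Suppose $u_K\ge0$, and let $w,\phi$ be weak limits of $w^k,\phi^k$.

If some $\varepsilon_i^k$ had a positive limit, then $(V_i-w)_+\le|\phi|$. This is impossible, since the left side has $L^{p+1}$ norm bounded below.

So all scales tend to zero, and $u_K=w+\phi$ is $H_0^1$-close to $\mathcal C$. Thus $u_K=w_y$ for a critical point $y$ of $J_0$ near $\Pi\mathcal C$. A real analytic function has finitely many critical values on a compact set, so $J(u_K)=c_0$. This contradicts (21). ∎

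## 7. Proof of Theorem B

Let $N\in\{4,5\}$, and let $\lambda>\lambda_1$ not be an eigenvalue. Iterating $\mathsf G=G+\lambda G\mathsf G$ and using (3) gives

$$|\mathsf G-G|(x,x')\le\tfrac12G(x,x')+Ch(x)h(x'). \tag{22}$$

Up to a locally Lipschitz function, $\mathsf G-\Gamma$ is a positive multiple of $\log(1/|x-x'|)$ if $N=4$, and of $1/|x-x'|$ if $N=5$. Hence, as $a_i\to0$ with $x_i$ in a compact subset of $\Omega$,

$$\begin{aligned}\tfrac12\int\rho_i(\mathsf G\rho_i-U_i)&=\mathfrak m(a_i)+a_i^2\,\mathsf r(x_i)+o(a_i^2),\\ \int g_{i0}(\mathsf G\rho_i-U_i)&=a_i\mathfrak m'(a_i)+2a_i^2\,\mathsf r(x_i)+o(a_i^2).\end{aligned} \tag{23}$$

Here $\mathsf r$ is continuous and, for some $\mu>0$,

$$\mathfrak m(a)=\mu a^2\log(1/a)\ \ (N=4),\qquad \mathfrak m(a)=\mu a^{4/3}\ \ (N=5).$$

### A maximization problem

Put $q=4/(N-2)$ and fix a small $\delta>0$. A *shape* is $\sigma=(e_i,x_i)_{i=1}^K$ with distinct centers and

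$$e_i>0,\qquad\sum e_i^q=K,\qquad h_i>\delta.$$

We will take $a_i=te_i$. Define

$$Q(\sigma)=-\frac12\sum_{i\ne j}e_ie_j\mathsf G(x_i,x_j),\qquad Q^*=\sup Q.$$

By (22), $Q\le C(\sum e_ih_i)^2\le CK^2$.

Let $\omega_1>0$ be the first eigenfunction. Since $\int\omega_1\mathsf G\omega_1<0$, some compactly supported smooth probability density $\varrho$ has $\int\varrho\,\mathsf G\varrho<0$. Take $e_i=1$ and average over independent centers with density $\varrho$. This gives $Q^*\asymp K^2$, uniformly for small $\delta$.

For $N=5$, let $t_0\asymp K^{-3/2}$ minimize $t^2Q^*-\mu Kt^{4/3}$, and put

$$M(\sigma)=\int\mathcal F\Big(\min\Big\{\Big|\sum e_j\mathsf G(\cdot,x_j)\Big|,\ K\log K\Big\}\Big).$$

Define $\mathcal S=Q+Q_1$ and $\mathcal S^*=\sup\mathcal S$, where

$$Q_1=-\sum e_i^2\,\mathsf r(x_i)+\begin{cases}\mu\sum e_i^2\log e_i,&N=4,\\-t_0^{4/3}M(\sigma),&N=5.\end{cases}$$

Since $e_i\le K^{1/q}$, we have $Q_1=o(K^2)$. Moreover, $Q_1$ is $o(K)$-Lipschitz for the total variation distance between the measures $\sum e_i\delta_{x_i}$.

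**Lemma 9.** *There are $c,C>0$ and $c_2\in(0,\mu/2)$, independent of small $\delta$, such that for large $K$ every shape in $\mathcal U=\{\mathcal S\ge\mathcal S^*-c_2K\}$ satisfies*

$$c\le e_i\le C,\qquad h_i\ge c,\qquad \sum_{j\ne i}G(x_i,x_j)\le CK. \tag{24}$$

*The same holds with $Q_1$ replaced by zero.*

*Proof.* On $\mathcal U$ we have $Q\ge cK^2$, and hence $\sum e_jh_j\ge cK$. Fix $i$ and put $v=-\sum_{j\ne i}e_j\mathsf G(\cdot,x_j)$. Then

$$v\le CKh-\frac12\sum_{j\ne i}e_jG(\cdot,x_j),\qquad \int v\,\omega_1=\frac{\sum_{j\ne i}e_j\omega_1(x_j)}{\lambda-\lambda_1}\ge cK.$$

So there is $x_*$, different from the centers, with $v(x_*)\ge cK$. It satisfies $h(x_*)\ge c>\delta$.

Replace $(e_i,x_i)$ by $(e_*,x_*)$, where $e_*\in(0,1)$. This changes $Q$ to

$$Q'=Q-e_iv(x_i)+e_*v(x_*)\asymp K^2.$$

Restore the normalization by multiplying all weights by $\theta=(1+(e_*^q-e_i^q)/K)^{-1/q}$. Since $\theta^2Q'\le Q^*$, we have $\theta\le C$. The whole operation therefore has total variation $O(1+e_i^q)$.

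By convexity, $\theta^2-1\ge2(e_i^q-e_*^q)/(qK)$. Thus $\mathcal S$ increases by at least

$$K\big(ce_*-Ce_*^q-o(1)\big)+cKe_i^q-e_iv(x_i).$$

Fix $e_*$, and then $c_2$, so that the first term is at least $2c_2K$. The increase cannot exceed $c_2K$. Hence

$$c_2+ce_i^q+\frac{e_i}{2K}\sum_{j\ne i}e_jG(x_i,x_j)\le Ce_ih_i.$$

As this holds for every $i$, (24) follows. ∎

Fix $\delta<c$. Then $\mathcal U$ is a compact subset of the manifold of shapes, and $\mathcal S$ has a maximizer $\sigma^*$.

For $N=4$, define $t_0$ by $\mathcal S^*+\mu K\log t_0=-\mu K/2$. Then $\log(1/t_0)\asymp K$.

### Expansion of the energy

Let $\sigma\in\mathcal U$ and $t\in[t_0/2,2t_0]$. Put $A=Kt$ and $\varepsilon=\max\varepsilon_i$. A dot denotes $t\partial_t$. We have $\mathcal N\le CA=o(1)$, so Lemma 4 applies. Put $F=J(u)-Kb$. Since $J$ is even, we change signs and write $\widetilde W=\mathsf G\sum\rho_i$.

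By (24), the balls $B_i=B(x_i,d)$ with $d=cK^{-1/(N-2)}$ have disjoint doubles. If $N=5$, then

$$A\asymp K^{-1/2},\qquad \varepsilon\asymp K^{-1},\qquad \varepsilon/d\asymp K^{-2/3}.$$

If $N=4$, these three quantities are exponentially small.

By (24) and the expansion of $\mathsf G$, on $B_i$ we have

$$U_i\ge cA,\qquad |\widetilde W-U_i|+|\dot{\widetilde W}-\dot U_i|+\sum_{j\ne i}U_j\le CA.$$

On $\Omega'=\Omega\setminus\bigcup B_i$ we have $|\widetilde W|+|\dot{\widetilde W}|+\sum U_j\le CA$.

The error $\widetilde{\mathcal E}=f(\widetilde W)-\sum\rho_i$ and its dot derivative are therefore bounded by $C(A\sum U_i^{p-1}1_{B_i}+A^p)$. By Lemma 2(a), their squared $H^{-1}$ norms are at most

$$CA^2\sum\int_{B_i}U_i^{p-1}+CA^{2p}\le CA^2K^{-4/3}=o(Kt^2). \tag{25}$$

Hence $J(u)=J(\widetilde W)+o(Kt^2)$.

The same estimate holds for the dot derivative. Indeed, Taylor's formula, the bound $|\dot{\widetilde W}|\le C\Xi$ and the differentiated constraints give

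$$\dot F=-\int\widetilde{\mathcal E}\,\dot{\widetilde W}-\int\dot{\widetilde{\mathcal E}}\,\phi-\sum c_{il}\int\dot g_{il}\phi+O(\|\phi\|^2).$$

All terms but the first are $o(Kt^2)$.

Now expand about $U_i$ on each $B_i$. The quadratic remainders are bounded by (25). The tails satisfy

$$\sum\int_{\mathbb R^N\setminus B_i}\rho_i(U_i+|\widetilde W|)\le CA^2(\varepsilon/d)^2=o(Kt^2).$$

We obtain

$$\begin{aligned}F&=-\tfrac12\sum\int\rho_i(\widetilde W-U_i)-\int_{\Omega'}\mathcal F(\widetilde W)+o(Kt^2),\\ \dot F&=-\sum\int g_{i0}(\widetilde W-U_i)+O(A^{p+1})+o(Kt^2).\end{aligned} \tag{26}$$

Both $\rho_j$ and $g_{j0}$ are radial about $x_j$ and have integral $a_j$. Let $r=|x-x_j|$. A second-order Taylor expansion of the kernel on $B(x_j,cr)$, with a direct bound on the tails, shows that $\mathsf G\rho_j(x)$ and $\mathsf Gg_{j0}(x)$ both equal

$$a_j\mathsf G(x,x_j)+O\big(a_jr^{2-N}(\varepsilon/r)^{7/4}\big).$$

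In the pair interactions we may therefore replace the bubbles by point masses. By (24), the total error is $O(A^2(\varepsilon/d)^{7/4})=o(Kt^2)$.

For $N=5$, the same estimate and $|\bigcup B_i|=O(K^{-2/3})$ give

$$\int_{\Omega'}\mathcal F(\widetilde W)=t^{10/3}M(\sigma)+o(Kt^2).$$

For $N=4$, this integral and $A^{p+1}$ are both $o(Kt^2)$.

Put $s=t/t_0$ and $\mathsf d=(\mathcal S-\mathcal S^*)/K\in[-c_2,0]$. Let $\widehat F$ be $F/(Kt_0^2)$ minus a suitable constant.

If $N=4$, (23) and (26) give

$$\widehat F=s^2\big(\mathsf d+\mu\log s-\tfrac\mu2\big)+\tfrac\mu2+o(1),\qquad s\partial_s\widehat F=2s^2(\mathsf d+\mu\log s)+o(1).$$

If $N=5$, each of the two terms of $Q_1$ is $O(K^{7/5})$ on shapes satisfying (24). Applying Lemma 9 also to a maximizer of $Q$ shows that $Q=Q^*+O(K^{7/5})$ on $\mathcal U$. Thus (23) and (26) give

$$\widehat F=\mathsf d+\frac{Q^*}K\Big(s^2-\frac32s^{4/3}+\frac12\Big)+O(K^{2/5}|s-1|)+o(1),$$

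$$s\partial_s\widehat F=\frac{2Q^*}K(s^2-s^{4/3})+O(K^{2/5}).$$

In particular, $\partial_s\widehat F=0$ then forces $s-1=O(K^{-3/5})$.

In both dimensions, the following hold on $\mathcal U\times[\frac12,2]$:

1. $\widehat F(\sigma^*,s)\ge-o(1)$ for all $s$.
2. $\partial_s\widehat F<0$ at $s=\frac12$, and $\partial_s\widehat F>0$ at $s=2$.
3. If $\partial_s\widehat F=0$, then $\widehat F\le\mathsf d+o(1)$.

### The critical point

Suppose $\widehat F$ has no critical point in this compact set. By properties 2 and 3, there is a strictly decreasing field on $\{\widehat F\ge-c_2/4\}$ that is a multiple of $\partial_s$ near $\{\mathsf d\le-c_2/2\}$ and near $s=\frac12,2$. Cut it off between the levels $-c_2/4$ and $-c_2/8$.

Its forward flow preserves $\mathcal U\times[\frac12,2]$. In finite time it carries $\mathcal U\times\{1\}$ into $\{\widehat F\le-c_2/8\}$.

The shape component of this deformation is the identity where $\mathsf d\le-c_2/2$. It therefore extends to a compactly supported homotopy of the identity on the manifold of shapes. Its final map has mod 2 degree one, so it takes the value $\sigma^*$. This contradicts property 1.

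Thus $F$ has a critical point. By Lemma 4 it gives a solution $u_K$ of (1) with $J(u_K)=Kb+o(1)$. Testing (1) with $\omega_1$ shows that every nonzero solution changes sign when $\lambda>\lambda_1$. ∎
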